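# Entire functions of finite order without escaping curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there are transcendental entire functions of every finite order, including order zero, whose escaping set contains no non-constant curve. This answers Fatou's question on escaping curves in the negative for functions of finite order. We also find the exact rate of growth at which this phenomenon begins. It is given by the divergence of a series, and when the series converges the escaping set always contains closed curves surrounding the origin.

## 1. Introduction

Let $f$ be a transcendental entire function and let $f^n$ denote its $n$th iterate. Much of what is known about the dynamics of $f$ comes from the *escaping set*
$$I(f):=\{z\in\mathbb C: f^n(z)\to\infty\}.$$
Eremenko [Ere] showed that $I(f)$ is nonempty and that its boundary is the Julia set. Rippon and Stallard [RS05] showed that it always contains an unbounded closed connected set. See [BR] for a survey.

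In 1926, Fatou [Fat] observed that the escaping sets of certain functions contain curves to infinity, and asked whether this holds much more generally. Such curves are now called *dynamic rays*. The known answers depend on the *order*
$$\rho(f):=\limsup_{r\to\infty}\frac{\log\log M(r,f)}{\log r},\qquad M(r,f):=\max_{|z|=r}|f(z)|.$$
Rottenfußer, Rückert, Rempe and Schleicher [RRRS] proved that if $f$ has finite order and a bounded set of singular values, then every escaping point can be joined to infinity by a curve in $I(f)$; see also Barański [Bar]. They also constructed a function with bounded singular set whose escaping set contains no curve. That example has infinite order, as do the more slowly growing examples of Brown [Bro]. Martí-Pete, Rempe and Waterman [MRW] later showed that a component of $I(f)$ can be a single point, which disproved a conjecture of Eremenko.

In the punctured plane, finite order is enough by itself. Fagella and Martí-Pete [FM, Theorem 1.4] proved that every escaping point of a finite order transcendental self-map of $\mathbb C^*$ can be joined to $0$ or $\infty$ by an escaping curve. By lifting, they obtained rays for some entire functions with unbounded singular set. It is natural to ask whether finite order also forces the existence of rays in the plane. Our first result shows that it does not force the existence of any escaping curve, however short. To our knowledge, no function of finite order was previously known to lack even an escaping curve to infinity.

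**Theorem 1.1.** *For every $\rho\in[0,\infty)$ there is a transcendental entire function $f$ of order $\rho$ such that every continuous map $[0,1]\to I(f)$ is constant.*

The question is then which growth conditions do force escaping curves. Put $E_0:=1$ and $E_{n+1}:=\exp E_n$. Given a sequence $(\varepsilon_n)$, consider the condition
$$\log M(r,f)\le r^{\varepsilon_n}\quad\text{for } E_n\le r\le E_{n+1}\text{ and all large } n.\tag{1.1}$$

**Theorem 1.2.** *Let $(\varepsilon_n)$ be non-increasing, with $\varepsilon_n\ge n^{-2}$.*

*(a) If $\sum\varepsilon_n<\infty$, then for every transcendental entire $f$ satisfying (1.1) and every $R>0$, the set $I(f)$ contains a closed curve in $\{|z|>R\}$ that winds once around the origin.*

*(b) If $\sum\varepsilon_n=\infty$, then there is a transcendental entire $f$ satisfying (1.1) such that $I(f)$ contains no non-constant curve.*

A series of this kind was introduced by Rippon and Stallard [RS13], who showed that it decides whether the fast escaping set must be a spider's web. The loops of a spider's web are continua, and need not be curves.

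The functions in Theorems 1.1 and 1.2(b) are limits of polynomials. At each stage we arrange that a very crooked arc, which we call a *wall*, is eventually mapped into the unit disc. A curve that avoids the preimages of the wall then has to oscillate many times. Mapping the wall into the unit disc in one step would need very fast growth. Instead we *fold* it: each iterate collapses only a short piece at its outer end. The growth condition allows a piece of relative length about $\varepsilon_n$ at the $n$th scale, so any wall can be folded completely when $\sum\varepsilon_n=\infty$.

Crookedness goes back to the construction of the pseudo-arc [Bin], and forced oscillation is also the obstruction to curves in [RRRS]. Non-escaping barriers obtained by approximation are used in [MRW]. Hörmander's estimate was used to construct entire functions with prescribed dynamics and controlled growth in [EGP].

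**Remark 1.3.** We do not know whether, in case (a), the set $I(f)$ must also contain a curve to infinity.

**Structure of the paper.** In Section 2 we prove Theorem 1.2(a). Section 3 describes two ways of modifying a polynomial far from the origin, and in Section 4 we combine them to fold a wall. In Section 5 we choose the shape of the wall. Theorems 1.1 and 1.2(b) are proved in Section 6.

**Notation.** The open unit disc is denoted by $\mathbb D$. A *continuum* is a nonempty compact connected set. From Section 3 on we write $z=e^\zeta$ and $\zeta=x+iy$, so that $x=\log|z|$.

## 2. Escaping curves for functions of slow growth

In this section $f$ is transcendental and satisfies (1.1) with $\sum\varepsilon_n<\infty$. Then $f$ has order zero, so $f(z)=cz^j\prod_i(1-z/z_i)$, with infinitely many factors. Let $n(x)$ be the number of zeros in $\{|z|\le e^x\}$ and let $N(x)$ be the mean of $\log|f|$ on $\{|z|=e^x\}$. Then $N$ is convex, $N'=n$ almost everywhere and $N(x)/x\to\infty$. Moreover,
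$$\log|f(z)|=N(x)+\sum_i\log|1-u_i|\quad\text{for }|z|=e^x,\tag{2.1}$$
where $u_i$ is whichever of $z/z_i$ and $z_i/z$ has modulus at most one. Put $A(x):=\{z:|\log|z|-x|<2\}$. Lengths and areas are measured in the metric $|dz|/|z|$.

**Lemma 2.1.** *There is $C>0$ such that, for all large $X$ and all $k\ge1$, every $x\in[0,X]$ outside a set of measure $C(\log n(2X)+X/k^2)$ has the following property.*

*$(\mathrm P_k)$ There is an annulus $A'(x)\subseteq\{|\log|z|-x|<1\}$ surrounding the origin such that $f:A'(x)\to A(N(x))$ is a covering, and the preimage in $A'(x)$ of the circle $\{|z|=e^{N(x)}\}$ has length at most $Ck$.*

*Proof.* We may assume that $x$ is large. We discard three sets.

Fix a small $\theta>0$ and let $\nu$ be the Stieltjes measure of $\log\max\{n,1\}$. First discard those $x$ for which $\nu([x-h,x+h])>\theta h/4$ for some $h\ge1$. Since $f$ has order zero, only $h\le X$ can occur. By the Hardy–Littlewood maximal inequality, the discarded set has measure $O(\log n(2X))$. The remaining $x$ satisfy
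$$|n(x+h)-n(x)|\le\theta n(x)e^{|h|/2}\quad\text{for all }h\in\mathbb R.$$
Hence the sum in (2.1) is at most $O(\theta n(x))$ on the circle of radius $e^{x-1}$. Averaging $\sum\log(1-|u_i|)$ over radii shows that it is at least $-O(\theta n(x))$ on some circle of radius between $e^{x+1/2}$ and $e^{x+1}$. For small $\theta$, it follows that $\log|f|<N(x)-n(x)/4$ on the first circle and $\log|f|>N(x)+n(x)/4$ on the second.

Let $H(t)$ be the component of $\{\log|f|<t\}$ that contains the origin. For $|t-N(x)|\le2$, it is a topological disc whose boundary lies between these two circles, and $f$ has degree at most $2n(x)$ on it.

List the critical points $c_1,c_2,\dots$ in the order in which they enter $H(t)$ as $t$ increases. If $c_i\in H(N(x)+2)$, then $i\le2n(x)$ by the Riemann–Hurwitz formula. The set of $x$ with $n(x)\ge i/2$ and $|N(x)-\log|f(c_i)||\le2$ has measure at most $8/i$. We discard these sets for $i\le 2n(X)$, at a cost of $O(\log n(X))$. For the remaining $x$, the set
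$$A'(x):=H(N(x)+2)\cap f^{-1}(A(N(x)))$$
is an annulus that covers $A(N(x))$ with degree $d\le2n(x)$.

For fixed $z$, the integral of $n(x)$ over the set of $x$ with $z\in A'(x)$ is at most $4$. Thus $\int n(x)\operatorname{area}A'(x)\,dx=O(X)$. Discarding a set of measure $O(X/k^2)$, we obtain $n(x)\operatorname{area}A'(x)\le k^2$. Apply the sub-mean value inequality and the Cauchy–Schwarz inequality to the derivative of the inverse of $f$ in logarithmic coordinates. This bounds the required length by $O((d\operatorname{area}A'(x))^{1/2})=O(k)$. ∎

*Proof of Theorem 1.2(a).* Take $X_0$ large, and put $X_{k+1}:=N(X_k)\ge3X_k$ and
$$\delta_k:=\sup\{X^{-1}\log n(2X):X_k\le X\le X_{k+1}\}.$$
We claim that $\sum\delta_k<\infty$. Call $k$ *exceptional* if $\delta_k>X_k^{-1/2}$; the other terms have a finite sum. For exceptional $k$ we have $X_{k+3}\ge n(2X_{k+1})\ge\exp\sqrt{X_k}$. Hence at most six exceptional $k$ satisfy $E_j\le X_k<E_{j+1}$. For these, $\delta_k\le3\varepsilon_j$ by (1.1). This proves the claim.

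Redefine $N$ on $[0,X_0]$ to be linear and to vanish at $0$. It is still convex and increasing, and so is its iterate $N^k$. The image under $N^k$ of Lebesgue measure on $[0,X_1]$ therefore has a non-increasing density. It is thus a superposition of uniform measures on intervals $[0,X]$ with $X\le X_{k+1}$. By Lemma 2.1, the set of $x_0\in[X_0,X_1]$ for which $x_k:=N^k(x_0)$ fails $(\mathrm P_k)$ has measure $O(\delta_k+k^{-2})$. By the Borel–Cantelli lemma, we can choose $x_0$ and an arbitrarily large $k_0$ such that $x_k$ satisfies $(\mathrm P_k)$ for all $k\ge k_0$.

Let $d_k$ be the degree of $f$ on $A'(x_k)$ and put $\sigma_k(t):=\exp(x_k+2\pi it)$. Lift $t\mapsto\sigma_{k+1}(d_kt)$ to a closed curve in $A'(x_k)$. Linear interpolation in logarithmic coordinates gives a homotopy from $\sigma_k$ to this lift, whose tracks have hyperbolic length $O(k)$ in $A(x_k)$.

The inclusion $A'(x_k)\subseteq A(x_k)$ contracts hyperbolic lengths by a factor of at least $2$. Lifting the homotopies in turn to $A(x_{k_0})$, we obtain closed curves $\gamma_k$, with $\gamma_{k_0}=\sigma_{k_0}$ and
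$$f^{k-k_0}(\gamma_k(t))=\sigma_k(d_{k_0}\cdots d_{k-1}t),$$
such that the distance from $\gamma_k(t)$ to $\gamma_{k+1}(t)$ is $O(k2^{-k})$. Their uniform limit $\gamma$ winds once around the origin, and $f^{k-k_0}(\gamma)\subseteq\overline{A(x_k)}$ for all $k\ge k_0$. Hence $\gamma\subseteq I(f)$. ∎

## 3. Modifying a polynomial far from the origin

Let $b$ be large. We say that a polynomial $p$ of degree $d\ge100$ with leading coefficient $\lambda$ is *prepared for $b$* if $p(0)=0$, all its critical points escape, and
$$|\log|\lambda||\le db/10,\qquad |p(z)/(\lambda z^d)-1|\le1/2\quad\text{for }x\ge b/10.$$
Put $L(\zeta):=d\zeta+\log\lambda$. By the Schwarz lemma,
$$\log p(e^\zeta)=L(\zeta)+O(e^{b/10-x})\quad\text{and}\quad\log|p|\ge 0.3\,db\qquad\text{for }x\ge b/2.\tag{3.1}$$

Let $S$ consist of $0$, the critical points, and the points of their orbits with $x\le b/2$. The first point of a critical orbit with $x>b/2$ is called its *exit point*. Let $s$ be the monic multiple of $p'(z)\prod_{a\in S}(z-a)$, and put $k:=\deg s\ge d$. All zeros of $s$ satisfy $x\le b/2$.

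**Definition 3.1.** Let $b/2+2\le b'<b$. A polynomial $\tilde p$ of degree $\tilde d\ge2d$ with leading coefficient $\tilde\lambda$ is a *modification of $p$ in the zone $b'<x<b+3$* if:

- (M1) $s$ divides $\tilde p-p$, and $|\tilde p-p|\le e^{-b}\max\{|p|,1\}$ for $x\le b'$;
- (M2) $|\tilde p|\ge10|p|$ and $\tilde p(z)=\tilde\lambda z^{\tilde d}(1+O(e^{-b/4}))$ for $x\ge b+3$.

By (M1) and Rouché's theorem, $p$ and $\tilde p$ have the same critical points in $\{x\le b/2+1\}$, and these have the same orbits up to their exit points. We call the other critical points of $\tilde p$ *new*. By (M2), points with $x\ge b+3$ escape under $\tilde p$. By (M2) and Cauchy's estimate on the circle $x=b/2$,
$$-\tilde d(b+3)\le\log|\tilde\lambda|\le0.\tag{3.2}$$

The first modification collapses the end of a Lipschitz graph and leaves a parallel strip almost unchanged.

**Lemma 3.2 (One fold).** *For every $\Lambda\ge1$ there is $C\ge1$ such that the following holds for large $b$. Let $p$ be prepared for $b$, let $\gamma:\mathbb R\to\mathbb R$ be $\Lambda$-Lipschitz, and suppose that*
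$$\log(kb)\le\ell\le b/(10C),\qquad k\ell\le db/20.$$
*Put $\mu:=kb^2$, $x_0:=b-\ell$ and $\zeta^*:=x_0+i\gamma(x_0)$. Then there is a modification $\tilde p=pq$ in the zone $x_0-3<x<b+3$, with $\mu\le\tilde d\le e^{C\ell}$, such that:*

*(a) The exit points and the new critical points are mapped into $\{x\ge b+3\}$.*

*(b) On the tube*
$$x_0-3\le x\le b+\tfrac1{10},\qquad|y-\gamma(x)|\le\tfrac1{10}\min\{1,\mu^{-1}+|x-x_0|\},$$
*a branch of $\log\tilde p(e^\zeta)$ equals $L(\zeta)+O(b^{-2})$ for $x\le x_0$ and $L(\zeta^*)+O(b^{-2})$ for $x\ge x_0$. For $x\ge x_0+1$, the error is $O(e^{-b/2})$.*

*(c) We have $|q-1|\le e^{-b}$ on the strip $x_0-3\le x\le b+1$, $|y-\gamma(x)-\pi|\le1$. Moreover, $|q|\ge1/2$ along a path from $x=b+1$ to $x=b+3$ on which $|y-\gamma(x)-\pi|\le1/2$.*

*Proof.* All constants depend only on $\Lambda$. For $1\le i\le4$, let $K_i$ consist of $0$ and the image under $\exp$ of the three sets
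$$\begin{aligned}
&x\le x_0-3+\tfrac i{10};\\
&x_0-3\le x\le b+2+\tfrac i{10},\quad|y-\gamma(x)-\pi|\le1+\tfrac i{10};\\
&x_0-3\le x\le b+\tfrac i{10},\quad|y-\gamma(x)|\le\tfrac i{10}\min\{1,\mu^{-1}+|x-x_0|\}.
\end{aligned}$$
Thus $K_i$ is a disc with a strip and a tube attached, and its complement is connected. In the $\zeta$-plane, the distance from $K_i$ to the complement of $K_{i+1}$ is at least a constant times $1/\mu$.

*The model.* The zeros of $1+e^{\mu(\zeta-\zeta^*)}$ lie on the line $x=x_0$, at distance at least $\pi/\mu$ from $\zeta^*$. Hence
$$F(\zeta):=\mu^{-1}\log\bigl(1+e^{\mu(\zeta-\zeta^*)}\bigr)$$
is holomorphic on the tube of $K_4$. There $F=O(1/\mu)$ for $x\le x_0$ and $F=\zeta-\zeta^*+O(1/\mu)$ for $x\ge x_0$. Both errors are $O(e^{-\mu})$ when $|x-x_0|\ge1$.

Let $\chi_0$ be a smooth function that vanishes for $x\le x_0-2$ and equals one for $x\ge x_0-1$. Put $h:=1+\chi_0(x)(e^{-dF}-1)$ on the tube, and $h:=1$ on the rest of $K_4$. Then $|h|\le2$ and $\bar\partial h=O(de^{-\mu})$.

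*Approximation.* Let $g$ be the Green's function of the complement of $K_2$ with pole at infinity, extended by zero. Then $g\ge1$ for $x\ge b+4$. Any point of $K_4\setminus K_3$ can be joined to $\{x=b+4\}$ by moving away from $K_2$ and then following one of the curves $y=\gamma(x)\pm1$. This gives a Harnack chain of $O(\ell+\log\mu)=O(\ell)$ discs. Hence $g\ge e^{-C_1\ell}$ on $K_4\setminus K_3$. Put $n:=\lceil\mu e^{C_1\ell}\rceil$.

Let $\chi$ be a cut-off function that equals one on $K_3$, is supported in $K_4$, and has gradient $O(\mu)$ in the $\zeta$-plane. By Hörmander's theorem [Hör, Theorem 4.4.2], the equation $\bar\partial u=\bar\partial(\chi h)$ has a solution with
$$\int_{\mathbb C}\frac{|u|^2e^{-2ng}}{(1+|z|^2)^2}\le\int_{\mathbb C}|\bar\partial(\chi h)|^2e^{-2ng}=O(\mu^3e^{-2\mu}).$$
So $Q_0:=\chi h-u$ is a polynomial of degree at most $n$. Near each point of $K_1$, the function $h$ differs from a holomorphic function by $O(de^{-\mu})$. Since $g=0$ on $K_2$, the sub-mean value inequality gives $|Q_0-h|\le e^{-2\mu/3}$ on $K_1$.

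Apply Hermite's interpolation formula on the circle $|z|=2e^{b/2}$. It shows that the remainder of $Q_0-1$ modulo $s$ is at most $e^{2kb-2\mu/3}$ for $x\le b+3$. Subtracting this remainder, we obtain a polynomial $Q\equiv1\pmod s$ of degree at most $n$ with $|Q-h|\le e^{-\mu/2}$ on $K_1$.

*The leading term.* Put $n':=10\lceil\ell\rceil n$ and
$$T(z):=e^{-(k+n')(b+3/2)}s(z)z^{n'},\qquad c_0:=e^{-2b-2d\ell}\big/\max_{x\le b+3}|s|.$$
Let $q:=Q+T+cs$, where $|c|\le c_0$. For $x\le b+1$ we have $|T|\le2e^{-n'/2}$, so $|q-h|\le2e^{-2b-2d\ell}$ on that part of $K_1$. Since $|h|\ge e^{-2d\ell}$ there, (3.1) gives (M1), (b) and the first part of (c).

For $x\ge b+2$, Bernstein's inequality $|Q|\le2e^{n(x-x_0+3)}$ gives $q=T(1+O(e^{-b}))$, and (M2) follows. On the strip with $b+1\le x\le b+2$, we have $q=1+T+O(e^{-b})$. The set where $1/3\le|T|\le3$ is a band of width $O(1/n')$. We cross it horizontally at a height where $T$ is nearly positive, which gives the path in (c). The bounds on $\tilde d$ hold for a suitable $C$.

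*The choice of $c$.* Write $\tilde p=ps(\Psi+c)$, where $\Psi:=(Q+T)/s$, and put $\tau:=c_0/(10\tilde d)$. The critical values of $\Psi$ and its values at the exit points are at most $3\tilde d$ in number. So we can choose $c$ such that none of them lies in the disc $U$ of centre $-c$ and radius $\tau$.

Outside the zone, (a) follows from (3.1), (M1) and (M2). Inside it,
$$|ps|\,\tau\ge\exp(0.3\,db-4k\ell-3b)\ge e^{7b},$$
which proves (a) for the exit points. Suppose that $z$ is a critical point in the zone with $|\tilde p(z)|\le e^{2b}$. Then $|\Psi(z)+c|\le e^{-5b}\tau$, and $\tilde p'(z)=0$ gives
$$|z\Psi'(z)|\le2(d+k)|\Psi(z)+c|\le e^{-4b}\tau.$$
On the other hand, $|\Psi|>2c_0$ for $x\ge b+3$, so the inverse branches of $\Psi$ on $U$ are bounded by $e^{b+3}$. Cauchy's estimate gives $|z\Psi'(z)|\ge e^{-b}\tau$, a contradiction. ∎

The second modification sends a small disc close to a prescribed point.

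**Lemma 3.3.** *Let $b$ be large and let $p$ be prepared for $b$, with $b\le d$ and $k\le4d\le e^{b/10}$. Let $|z_0|=e^{b-1}$ and $v\in\mathbb D$, and put $V:=\{|z-v|\le e^{-b}\}$. Then there is a modification $\tilde p$ in the zone $b-3<x<b+3$, of degree at most $d^4$, such that:*

*(a) The disc $|z/z_0-1|\le1/(10k)$ is mapped into $V$.*

*(b) The exit points and the new critical points are mapped into $V\cup\{x\ge b+3\}$.*

*(c) Within distance one of any given height, there is a horizontal segment crossing the zone in the $\zeta$-plane on which $|\tilde p|\ge|p|/2$.*

*Proof.* Put $\sigma:=s/s(z_0)$ and
$$\tilde p:=v+(p-v)(1-\sigma)^M,$$
where $M$ is an integer with $3db\le M\le3e^{22}db$. For $x\ge b-3$ we have $\sigma=(z/z_0)^k(1+O(ke^{-b/2}))$. This gives (M1), (M2) and (a). For (c), take a segment on which $\operatorname{Re}\sigma\le0$.

At a new critical point, either $\sigma=1$, and the critical value is $v$, or
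$$(1-\sigma)\,\frac{zp'}{p-v}=M\sigma\,\frac{zs'}{s}.$$
In the second case $|\sigma|\le10/M$, so $|\tilde p-v|\ge e^{-11}|p-v|$, and (3.1) applies.

Finally, let $z$ be an exit point. Then $\log|\tilde p(z)-v|=u-Mt$, where $u\ge0.3\,db$ and $t$ do not depend on $M$. The values of $M$ for which this lies in $[-b,4b]$ form an interval whose endpoints have ratio at most $1+20/d$. There are fewer than $d$ exit points, so the sum of $1/M$ over all such $M$ in our range is at most $21$. Hence some $M$ in the range satisfies (b). ∎

## 4. Folding a wall

From now on we fix $\rho\ge0$ and a non-increasing sequence with
$$n^{-2}\le\varepsilon_n\le n^{-1},\qquad\sum\varepsilon_n=\infty.$$
The upper bound is no restriction in Theorem 1.2(b), because $\sum\min\{\varepsilon_n,1/n\}$ still diverges, by Cauchy's condensation test.

**Definition 4.1.** A polynomial $p$ is *admissible* if $\deg p\ge100$, $p(0)=0$, all its critical points escape, and
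$$\log M(r,p)<r^{\rho+\varepsilon_n}\quad\text{for }E_n\le r\le E_{n+1}\text{ and }n\ge n_*.\tag{4.1}$$
Here $n_*$ is fixed so that $z^{100}+Az$ is admissible for some large $A$.

The filled Julia set of an admissible polynomial is a Cantor set. The difference between the two sides of (4.1) has a positive infimum, and admissibility is an open condition among polynomials of a given degree that fix the origin.

Let $p$ be admissible of degree $d$. Let $G$ be its Green's function and $\varphi$ its Böttcher coordinate, so that $\varphi\circ p=\varphi^d$ and $G=\log|\varphi|$ near infinity. We call the values of $G$ *levels*. Given a piecewise linear Lipschitz function $w:\mathbb R\to\mathbb R$, put
$$\Gamma:=\{g+iw(g):g\in\mathbb R\},\qquad\omega(g):=\varphi^{-1}(e^{g+iw(g)})\quad\text{for large }g.$$
A sequence of paths $B_m$ in the $\zeta$-plane *follows $\Gamma$ over $[u,u']$* if $d^{-m}B_m$ lies within $o(1)$ of $\Gamma$ and the real parts of its endpoints tend to $u$ and $u'$.

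**Proposition 4.2.** *Let $\alpha$ be large in terms of $p$, and let $\beta$ and $\eta>0$ satisfy $\beta-\alpha\ge10\eta$ and $\beta+6\eta<d(\alpha-6\eta)$. Put $W:=\omega([\alpha,\beta])$. Then there are admissible polynomials $P_m$, defined for large $m$ and converging locally uniformly to $p$, with the following properties.*

*(i) On any fixed disc, for large $m$, the polynomials $P_m$ and $p$ have the same critical points and agree on the critical orbits of $p$.*

*(ii) On $\{\alpha-6\eta\le G\le\beta+6\eta\}$ we have $P_m^m=\varphi^{d^m}e^{\psi_m}$, where the $\psi_m$ are holomorphic and uniformly bounded.*

*(iii) $P_m^j(W)\subseteq\mathbb D$ for some $j>m$.*

*(iv) Let $D$ and $\widehat G$ be the degree and the Green's function of $P_m$. There are $h=h_m>0$ and paths $B_m$ following $\Gamma$ over $[\alpha-4\eta,\beta+4\eta]$ such that:*

- *$\widehat G<h$ on $\{G\le\alpha+3\eta\}$;*
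- *$\widehat G>h/D$ on $\{(\beta+\eta)/d\le G\le\alpha-\eta\}$;*
- *$\widehat G>hD^{m-1}$ on $\exp B_m$;*
- *$\widehat G>hD^m$ on the part of $\exp B_m$ where $x\ge(\beta-3\eta)d^m$.*

*Proof.* All terms $o(1)$ refer to $m\to\infty$ and are uniform in the index $j$ below.

*Step 1: the successive folds.* Let $\Lambda:=\operatorname{Lip}(w)+1$, and let $C$ be given by Lemma 3.2. We construct polynomials $p_j$, numbers $b_j$ and $g_j$, and $\Lambda$-Lipschitz functions $\gamma_j$. Write $d_j,\lambda_j,k_j,L_j$ for the data attached to $(p_j,b_j)$ in Section 3, and put
$$\Delta_j:=d^md_0\cdots d_{j-1},\qquad\zeta_j(g):=\log p_j^{m+j}(\omega(g)).$$
The graph of $\gamma_j$ will contain $\zeta_j([\alpha-6\eta,g_j])$, the part of the wall that has not yet been folded.

Start with $p_0:=p$, $g_0:=\beta$ and $b_0:=\operatorname{Re}\zeta_0(\beta)=\beta d^m+O(1)$. Let the graph of $\gamma_0$ contain $\zeta_0([\alpha-6\eta,\beta+6\eta])$. Define $n(j)$ by $E_{n(j)}\le e^{b_j}<E_{n(j)+1}$, and put
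$$\ell_0:=\sqrt{b_0},\qquad\ell_j:=\varepsilon_{n(j)+1}b_j/(10C)\quad\text{for }j\ge1.$$
Let $p_{j+1}$ be given by Lemma 3.2 for $(p_j,b_j,\ell_j,\gamma_j)$, with fold point $\zeta_j^*$. Define $b_{j+1}$ and $g_{j+1}$ by
$$b_{j+1}:=\operatorname{Re}L_j(\zeta_j^*)+1,\qquad\operatorname{Re}\zeta_j(g_{j+1})=b_j-\ell_j-4.$$

We check that the lemma applies. For $j=0$ this is clear, since $k_0=O(\log b_0)$. Inductively,
$$0.8\,d_jb_j\le b_{j+1}\le2d_jb_j\le d_{j+1}\le e^{C\ell_j}.\tag{4.2}$$
So $p_{j+1}$ is prepared for $b_{j+1}$, by Lemma 3.2(a), (M2) and (3.2). Each critical orbit adds at most two points to $S$, so $k_{j+1}\le4d_{j+1}$. For $j\ge1$, the bounds on $\varepsilon_n$ give $b_j/\log\log b_j\le\ell_j=o(b_j)$. Together with (4.2), this shows that $d_{j-1}$ and $\ell_{j-1}$ are both $o(\ell_j)$. The hypotheses on $\ell_j$ follow.

Next we define $\gamma_{j+1}$. For $i\ge1$, on the annulus $b_{i-1}+3\le x\le b_i-\ell_i-3$, the logarithms of $p_i$ and of all later polynomials equal $L_i+O(e^{-b_{i-1}/4})$. Inside the first zone, these polynomials differ from $p$ by a relative error $O(e^{-b_0})$ wherever $|p|\ge1$. The orbit of the unfolded part of the wall stays in these regions, as we verify below. Cauchy's estimate and the chain rule then give
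$$\zeta_j'(g)=(1+o(1))\,\Delta_j\,(1+iw'(g))\quad\text{for }\alpha-6\eta\le g\le g_j.\tag{4.3}$$
Also $\zeta_{j+1}=L_j\circ\zeta_j+o(1)$ on $[\alpha-6\eta,g_{j+1}]$. Hence $\zeta_{j+1}$ traces a $\Lambda$-Lipschitz graph. We obtain $\gamma_{j+1}$ by continuing it to the right with a translate, by $o(1)$, of the image under $L_j$ of the graph of $\gamma_j$.

The unfolded part stays below each zone by the definition of $g_{j+1}$. To see that it stays beyond the previous zone, put $a_j:=\operatorname{Re}\zeta_j(\alpha-6\eta)$. By hypothesis, $a_1-b_0\to\infty$. By (3.2), we have $b_j\le(\beta+o(1))\Delta_j$ and, for $j\ge1$,
$$a_{j+1}/\Delta_{j+1}\ge a_j/\Delta_j-(b_{j-1}+4)/\Delta_j.$$
The subtracted terms add up to $\beta/d+o(1)$, which is less than $\alpha-6\eta$. Thus $a_j$, $b_j$ and $\Delta_j$ are comparable, and $a_j-b_{j-1}\to\infty$ as required.

By (4.3), for $j\ge1$ the difference $g_j-g_{j+1}$ is comparable to $\ell_j/\Delta_j$, and so to $\varepsilon_{n(j)+1}=o(1)$. By (4.2), $n(j+1)\le n(j)+1$. Since $\sum\varepsilon_n=\infty$, there is a first index $J$ with $g_{J-1}<\alpha$, and $g_J=\alpha-o(1)$.

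Choose $v\in\mathbb D$, independently of $m$, such that some iterate of $v$ under $p$ has level in $((\beta+\eta)/d,\alpha-\eta)$. This is possible because $G$ takes all small positive values in $\mathbb D$. Apply Lemma 3.3 to $(p_J,b_J)$ with $z_0:=\exp L_{J-1}(\zeta_{J-1}^*)$, and call the result $P=P_m=p_{J+1}$. The convergence $P_m\to p$, (i) and (ii) follow from (M1).

*Step 2: the orbit of the wall.* For $g\le g_j$, (M1) and the chain rule give
$$\log P^{m+j}(\omega(g))=\zeta_j(g)+O(b_je^{-b_j}).$$
This error is much smaller than the narrowest width of the tube in Lemma 3.2(b), and it remains $o(1)$ after multiplication by $d_j$.

We claim that, for $1\le j\le J$ and $g_j\le g\le\beta$, the point $\log P^{m+j}(\omega(g))$ lies within $o(1)$ of the graph of $\gamma_j$ and has real part in $[b_j-4d_{j-1}-2,\,b_j]$. Since $d_{j-1}=o(\ell_j)$, such points lie in the tube of the $j$th fold, at distance more than one beyond the fold point. The claim therefore follows by induction from Lemma 3.2(b).

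In particular, $P^{m+J}(W)$ lies within relative distance $O(e^{-b_{J-1}/2})$ of $z_0$. This is less than $1/(10k_J)$, so Lemma 3.3(a) gives (iii).

*Step 3: admissibility.* Put $a_j':=\operatorname{Re}\zeta_j(\alpha-\eta/2)$, and define the *gaps*
$$\mathcal A_j:=\{b_j+3\le x\le a'_{j+1}-1\}\quad(0\le j<J),\qquad\mathcal A_J:=\{x\ge b_J+3\}.$$
They are disjoint from the zones. The estimates of Step 1 and (M2) give
$$P(\mathcal A_j)\subseteq\mathcal A_{j+1}\cap\{x\ge b_{j+1}+4\}\quad(j<J),\qquad P(\mathcal A_J)\subseteq\mathcal A_J.\tag{4.4}$$
If $(\beta+\eta)/d\le G(z)\le\alpha-\eta$, then $P^{m+1}(z)\in\mathcal A_0$, so $z$ escapes without entering any zone. In particular a fixed neighbourhood of $v$ escapes. By Lemma 3.3(b), all critical points of $P$ escape.

Up to the inner radius of the first zone, (4.1) holds for $P$ by (M1). For larger $r$, let $j$ index the last zone whose inner radius is at most $r$. Then
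$$\log M(r,P)\le3d_{j+1}\log r,\qquad d_{j+1}\le\exp(\varepsilon_{n(j)+1}b_j/10).$$
If $r\le E_{n(j)+2}$, then $d_{j+1}\le r^{\varepsilon_{n(j)+1}/2}$. Otherwise $d_{j+1}\le\log r$. In both cases (4.1) follows, since $(\varepsilon_n)$ is non-increasing and $\varepsilon_n\ge n^{-2}$. So $P$ is admissible.

*Step 4: proof of (iv).* Call a point *regular* if it lies in no zone, or if it lies in the $j$th zone and $|p_{j+1}|\ge|p_j|/2$ there. Put $\nu(x):=d_jx+\log|\lambda_j|$ for $b_{j-1}+3\le x<b_j+3$, where $b_{-1}=-\infty$ and $b_{J+1}=\infty$. The function $\nu$ has slope at least $100$, and its jumps are upward by (M2). For large $x$, we have $\log|P|\ge\nu(x)-1$ at regular points and $\log|P|\le\nu(x)+1$ outside the zones. By induction along the orbits we obtain the following comparison.

(∗) *If $|z|\ge e|z'|$, $|z'|$ is large, the orbit of $z$ is regular and the orbit of $z'$ avoids the zones, then $\widehat G(z)>\widehat G(z')$.*

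Choose $i$ with $\alpha+4\eta\le g_i\le\alpha+5\eta$, and put
$$h:=D^{-m-i}\max\{\widehat G:x\le b_i+3\}.$$
The set $P^{m+i}(\{G\le\alpha+3\eta\})$ lies in $\{x<b_i\}$, so the first inequality in (iv) follows from the maximum principle. By (∗), we have $\widehat G>hD^{m+i}$ on $\mathcal A_i\cap\{x\ge b_i+4\}$. With (4.4), this gives the second inequality.

We now construct paths $B^{(J)},\dots,B^{(0)}$ whose points have regular orbits. The path $B^{(J)}$ starts at $x=\operatorname{Re}\zeta_J(\alpha-5\eta)$ and follows the graph of $\gamma_J+\pi$ to the right. It crosses the last zone along a segment given by Lemma 3.3(c), and so stays within $O(\Lambda)$ of that graph.

Suppose that $B^{(j+1)}$ has been constructed. Translate it by a multiple of $2\pi i$ so that its preimage under $L_j$ lies within vertical distance $1/10$ of the graph of $\gamma_j+\pi$. This is possible because $d_j\ge100$ and $d_{J-1}\to\infty$. Near this preimage, up to $x=b_j+1$, we have $\log P=L_j+o(1)$ by Step 1 and Lemma 3.2(c). So we can pull the path back by $\log P$, as far as $x=b_j+1/2$.

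Continue the resulting path to $x=b_j+3$ using Lemma 3.2(c), and then through $\mathcal A_j$ along the graph of $\gamma_j+\pi$. The points of the continuation are regular. By the lower bound for $|P|$, the maximum principle and (4.4), they are mapped into $\mathcal A_{j+1}\cap\{x\ge b_{j+1}+4\}$. This defines $B^{(j)}$, within vertical distance $1/2$ of the graph of $\gamma_j+\pi$.

Let $B_m$ be a subpath of $B^{(0)}$ that crosses from $x=(\alpha-4\eta)d^m$ to $x=(\beta+4\eta)d^m$. It follows $\Gamma$. The third inequality in (iv) follows from the second and from (∗), applied with $z'\in P^m(\{G=(\beta+\eta)/d\})$. Finally, the points of $B^{(0)}$ obtained by pulling back points of $B^{(i)}$ with $x\le b_i+4$ satisfy $x\le(g_i+o(1))d^m<(\beta-3\eta)d^m$. All other points are mapped by $P^i$ into $\mathcal A_i\cap\{x\ge b_i+4\}$. This gives the fourth inequality. ∎

## 5. Crooked walls

For an entire function $f$, put
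$$X(f):=\{z:|f^n(z)|\ge1\text{ for all }n\ge0\}.$$
We shall exclude curves from $X(f)$ by excluding countably many compact families of continua.

**Definition 5.1.** A *chain of type $(R,\delta,N)$* is a continuum in $\{|z|\le R\}$ of diameter at least $100\delta$ that is a union of $N$ continua, called *links*, each of diameter at most $\delta$.

Every non-constant curve is a chain of a type with $R,1/\delta,N\in\mathbb N$. The chains of a given type form a compact set in the Hausdorff metric. If $f_j\to f$ locally uniformly, then any limit of chains in $X(f_j)$ is a chain in $X(f)$.

**Lemma 5.2.** *Fix a type of chain, an admissible $p$, an integer $n_0$, and an interval $I=[\alpha-6\eta,\beta+6\eta]$ as in Proposition 4.2. Suppose that every annulus $\{t-\eta\le G\le t\}$ with $[t-\eta,t]\subseteq I$ contains at most one postcritical point of $p$. Then there is a piecewise linear Lipschitz function $w$ with the following property.*

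*Let $P_m$ be given by Proposition 4.2, and let $B_m$ be any paths that follow $\Gamma$ over some $[u,u']\subseteq I$. Then, for large $m$, there is no chain $Y$ and no $n\le n_0$ such that:*

*(a) $t:=\max\{G(z):z\in P_m^n(Y)\}$ lies in $[u+2\eta,u'-\eta]$;*

*(b) $P_m^{m+n}(Y)$ is disjoint from $\exp B_m$;*

*(c) if $\{t-\eta\le G\le t\}$ contains a postcritical point, then $P_m^n(Y)$ is disjoint from $\omega([t-\eta,t])$.*

*Proof.* We use $\log\varphi=g+i\theta$ as a coordinate on $\{G\in I\}$, and take preimages inside a fixed large disc. The maps $p^n$ are finite-to-one. By compactness, there is $\kappa>0$ such that the following holds for all $n\le n_0$ and all $P$ close enough to $p$.

(†) *If $P^n$ maps a continuum into a segment of length at most $5\kappa$ in this coordinate, then the continuum has diameter at most $\delta$.*

*The function $w$.* Put $\Theta:=2\pi d^{n_0}$ and $\kappa':=\kappa/(N+2)$. There is a piecewise linear map $\chi:[0,1]\to[0,\Theta]$, with $\chi(0)=0$ and $\chi(1)=\Theta$, that is *$\kappa'$-crooked*. This means that, whenever $a<a'$, there are $a\le c\le c'\le a'$ with
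$$|\chi(c)-\chi(a')|\le\kappa',\qquad|\chi(c')-\chi(a)|\le\kappa'.$$
It is given by the classical recursion [Bin] on a fine grid: to go from $0$ to $j$, go crookedly from $0$ to $j-1$, then to $1$, and then to $j$.

Let $w_1$ be the even $2\lambda$-periodic function with $w_1(g)=\chi(g/\lambda)$ on $[0,\lambda]$. It has the following property.

(‡) *If a compact interval $J$ is a union of $N+1$ closed intervals $J_i$, then $w_1(J)$ lies within $\kappa$ of some $w_1(J_i)$.*

Indeed, the extreme values of $w_1$ on $J$ are taken at the ends of a subinterval lying in one half-period. Applying crookedness $N+2$ times gives $2^{N+2}$ non-overlapping subintervals whose end values are within $\kappa$ of these extremes. One of them lies in a single $J_i$.

Let $w_0$ be a piecewise linear Lipschitz function such that, for $w:=w_0+w_1$, the curve $\omega$ passes through every postcritical point with level in $I$. We can take $w_0$ with values in $[0,2\pi]$ and with Lipschitz constant independent of $\lambda$. Call an interval *short* if its length is at most $(4N+12)\lambda$. Choose $\lambda$ so small that short intervals have length less than $\eta/2$, and $g+iw_0(g)$ varies by at most $\kappa$ on each of them.

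*The position of a chain.* Suppose that $Y$ and $n$ satisfy (a)–(c), and put $\Phi:=P_m^n$. Choose $t'\in[t-\eta,t-\eta/2]$ that is not the level of a postcritical point. On the component of $\Phi^{-1}(\{G\le t\})$ containing $Y$, the map $\Phi$ is proper of degree at most $d^{n_0}$. By Proposition 4.2(i), its critical values there are postcritical points of $p$. Call the components of $\Phi^{-1}(\{G\le t'\})$ *cores*.

Retract $\{G\le t\}$ onto $\{G\le t'\}$ along the vertical translates of $\Gamma$. By (c), the tracks that start in $\Phi(Y)$ contain no critical value of level at least $t'$. So the retraction lifts to $Y$, and $Y$ meets at most one core.

Let $Y'$ be a component of $Y\cap\Phi^{-1}(\{t'\le G\le t\})$, and put $I':=G(\Phi(Y'))$. By (b), there is a continuous branch of $\log P_m^{m+n}$ on $Y'$, and its values avoid all the paths $B_m+2\pi i\mathbb Z$. By Proposition 4.2(ii), there is therefore a branch $g+i\theta$ of $\log\varphi\circ\Phi$ on $Y'$ for which $\theta-w(g)$ has oscillation $o(1)$.

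For large $m$, this branch takes values in a region $c_1<\theta-w(g)<c_2$, $t'\le g\le t$, with $c_2-c_1\le\kappa$. By (c), we can take the region to be free of critical values. It is simply connected, so it carries an inverse branch of $\log\varphi\circ\Phi$ whose image contains $Y'$. Fix $c\in(c_1,c_2)$, and let $\xi(g)$ be the image of $g+i(w(g)+c)$ under that branch. By (†),
$$|z-\xi(G(\Phi(z)))|\le\delta\quad\text{for }z\in Y'.\tag{5.1}$$

A link that meets $Y'$ either lies in $Y'$, or meets it in continua that all reach the level $t'$, by the boundary bumping theorem. The level intervals of the latter continua are nested. Hence $I'$ is a union of at most $N+1$ closed intervals $J_i$ with $\operatorname{diam}\xi(J_i)\le3\delta$.

*Short intervals.* Let $J\subseteq I'$ be short, with no postcritical level in its interior. The inverse branch extends to the whole vertical strip over the interior of $J$. By (†) and continuity, $|\xi(g)-\xi(g')|\le\delta$ whenever $g,g'\in J$ and $|w_1(g)-w_1(g')|\le\kappa$. So (‡) gives $\operatorname{diam}\xi(J)\le5\delta$. There is at most one postcritical level in $I'$, so $\operatorname{diam}\xi(J)\le10\delta$ for every short $J\subseteq I'$.

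*Long intervals.* Suppose that $I'$ is not short, and consider its final subinterval of length $(4N+12)\lambda$. This contains a period $J$ of $w_1$ that lies in a single $J_i$ and contains no postcritical level. Fix $g\in J$. Since $w_1(J)=[0,\Theta]$, (†) shows that the whole component of $\Phi^{-1}(\{G=g\})$ through $\xi(g)$ lies within $\delta$ of $\xi(J)$. This component is thus a Jordan curve of diameter at most $5\delta$. It encloses the part of $\xi$ below the level $g$, and any core that $Y'$ meets.

In both cases $\operatorname{diam}\xi(I')\le15\delta$, so $\operatorname{diam}Y'\le17\delta$ by (5.1). If $Y$ meets no core, then $Y=Y'$. Otherwise every $Y'$ meets the same core, and one of them has $I'=[t',t]$, so this core has diameter at most $5\delta$. Either way $\operatorname{diam}Y\le39\delta$, which is a contradiction. ∎

## 6. Proofs of Theorem 1.1 and Theorem 1.2(b)

Fix a type of chain. The *height* of a chain with respect to a polynomial is the maximum of the Green's function on it. For an admissible polynomial, the heights of chains form a compact subset of $(0,\infty)$, since the filled Julia set is totally disconnected.

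A wall covers slightly less than a fundamental interval of levels, so one wall cannot remove chains of all heights. We therefore use two. The first clears a single height, up to powers of the degree, and the second covers the rest.

**Lemma 6.1.** *Every admissible $p$ is a locally uniform limit of admissible polynomials $P$ with the following property: for some $h>0$, no chain in $X(P)$ has height in $\{hD^j:j\in\mathbb Z\}$, where $D=\deg P$.*

*Proof.* Choose $\alpha$ large, $\eta$ small and $\beta:=\alpha+10\eta$ so that $[\alpha-6\eta,\beta+6\eta]$ contains no postcritical level. There is $n_0$ such that, for $P$ close to $p$, every chain $Y$ has an iterate $P^n(Y)$ with $n\le n_0$ and
$$t:=\max_{P^n(Y)}G\in[(\beta+\eta)/d,\ \beta+2\eta].$$
Take $w$ from Lemma 5.2, and take $P=P_m$, $h$ and $B_m$ from Proposition 4.2, with $m$ large. Let $Y\subseteq X(P)$ be a chain, and let $H$ be the maximum of $\widehat G$ on $P^n(Y)$. It suffices to show that $h/D<H<h$ or $h<H<Dh$. There are four cases.

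1. If $t\le\alpha-2\eta$, then $h/D<H<h$ by Proposition 4.2(iv).
2. If $\alpha-2\eta\le t\le\alpha+2\eta$, then $H<h$. By Lemma 5.2, $P^{m+n}(Y)$ meets $\exp B_m$, so $H>h/D$.
3. The case $\alpha+2\eta\le t\le\beta-\eta$ is excluded by Lemma 5.2. Indeed, $\log P^m(W)$ follows $\Gamma$ over $[\alpha,\beta]$, and $P^m(W)$ is disjoint from $X(P)$.
4. If $t\ge\beta-\eta$, then $H<Dh$, because $\{G\le\beta+2\eta\}\subseteq P(\{G\le\alpha\})$. Apply Lemma 5.2 to the part of $B_m$ after its last visit to $x=(\beta-3\eta)d^m$. This gives $H>h$. ∎

**Proposition 6.2.** *Every admissible $p$ is a locally uniform limit of admissible polynomials $P$ such that $X(P)$ contains no chain of the given type.*

*Proof.* By Lemma 6.1, we may assume that no chain in $X(p)$ has height in $\{hd^j:j\in\mathbb Z\}$. By compactness, this persists under small perturbations of the same degree.

We may also assume that any two critical orbits either merge, or have levels whose ratio is not a power of $d$. To arrange this, take a point $z_1$ far out on a critical orbit, beyond all mergers. Let $\psi$ be a diffeomorphism close to the identity, supported in a small disc around $z_1$ that contains no other postcritical point. Each orbit of $\psi\circ p$ meets this disc at most once. By the measurable Riemann mapping theorem, $\psi\circ p$ is conjugate to a polynomial close to $p$ that fixes $0$, by a map that is conformal near infinity. This replaces the level of $z_1$ by $G(\psi(z_1))$, and does not change the levels of critical orbits that miss $z_1$. Finitely many such perturbations suffice.

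Multiplying $h$ by a power of $d$, we may take it to be large. Distinct postcritical points with levels at least $h$ then have distinct levels. Put $\alpha:=h+7\eta$ and $\beta:=dh-7\eta$. If $\eta$ is small, the hypothesis of Lemma 5.2 holds. Moreover, there is $n_0$ such that the height of every chain in $X(p)$ lies in $d^{-n}[\alpha+3\eta,\beta-3\eta]$ for some $0\le n\le n_0$.

Take $w$ from Lemma 5.2 and $P_m$ from Proposition 4.2. Suppose that $X(P_m)$ contains a chain $Y_m$ for infinitely many $m$. A subsequence of these chains converges to a chain in $X(p)$. So, for some $n\le n_0$ and arbitrarily large $m$, the maximum of $G$ on $P_m^n(Y_m)$ lies in $[\alpha+2\eta,\beta-2\eta]$. The set $X(P_m)$ is forward invariant and is disjoint from both $W$ and $P_m^m(W)$. This contradicts Lemma 5.2, applied to the paths $\log P_m^m(W)$. ∎

*Proof of Theorem 1.2(b).* Take $\rho=0$, and enumerate the types $(R,\delta,N)$ with $R,1/\delta,N\in\mathbb N$. Starting from an admissible polynomial $f_0$, use Proposition 6.2 to choose admissible polynomials $f_j$ such that $X(f_j)$ contains no chain of the $j$th type. By compactness, the same is true for all entire functions in a closed neighbourhood $\mathcal U_j$ of $f_j$, in the topology of locally uniform convergence.

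Each $f_{j+1}$ can be taken arbitrarily close to $f_j$. So we can arrange that $f_j$ converges to a non-affine entire function $f\in\bigcap_j\mathcal U_j$. Then $f$ satisfies (1.1), by (4.1), and $X(f)$ contains no non-constant curve. In particular $f$ is transcendental, since for a nonlinear polynomial the set $X(f)$ contains a neighbourhood of infinity.

Suppose that $I(f)$ contains a non-constant curve, and hence an arc. The closed sets $f^{-n}(X(f))$ cover this arc. By Baire's theorem, one of them contains a subarc. The image of that subarc under $f^n$ is a non-constant curve in $X(f)$, which is a contradiction. ∎

*Proof of Theorem 1.1.* Take $\varepsilon_n=1/n$. For any $\rho\ge0$, the preceding proof gives a function of order at most $\rho$ without escaping curves. If $\rho>0$, we obtain order exactly $\rho$ by inserting the following step after each stage.

Let $p$ be admissible of degree $d$, and choose $t>0$ such that no number $td^j$, $j\in\mathbb Z$, is the level of a critical point. For large $m$, put
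$$r:=\exp(td^m),\qquad K:=\lfloor r^\rho\rfloor,\qquad P(z):=p(z)\bigl(1+(z/r)^K\bigr).$$
Then $P\to p$ as $m\to\infty$, the polynomial $P$ satisfies (4.1), and all points with $|z|\ge2r$ escape. The critical points of $P$ in $\{|z|\le r/2\}$ are close to those of $p$. By the choice of $t$, their orbits jump over the annulus $r/2\le|z|\le2r$, and so they escape. The other critical points satisfy $(z/r)^K=O(1/K)$, so their images have modulus greater than $2r$. Hence $P$ is admissible.

Finally, $\log M(3r,P)\ge r^\rho$. If the later polynomials are chosen close enough to $P$ on $\{|z|\le3r\}$, then the limit satisfies $\log M(3r,f)\ge r^\rho/2$ for a sequence of radii $r\to\infty$. Thus $f$ has order $\rho$. ∎
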